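\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\newcommand{\vol}{\mathop{\mathrm{vol}}\nolimits}
\newcommand{\Prob}{\mathop{\mathrm{Prob}}\nolimits}
\renewcommand{\Re}{\mathop{\mathrm{Re}}\nolimits}
\renewcommand{\Im}{\mathop{\mathrm{Im}}\nolimits}
\newcommand{\Id}{{\rm Id}}

\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Kc}{\mathscr{K}}
\newcommand{\Lc}{\mathscr{L}}
\newcommand{\Nc}{\mathscr{N}}
\newcommand{\Oc}{\mathscr{O}}
\newcommand{\Sc}{\mathscr{S}}
\newcommand{\Uc}{\mathscr{U}}
\newcommand{\Zc}{\mathscr{Z}}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
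\renewcommand{\P}{\mathbb{P}}

\title{Minimality and ergodicity for random holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a projective manifold of dimension at least 2 and $L$ an ample line bundle. Consider the foliations by Riemann surfaces defined by the sections of $TX\otimes L^d$. We show that the proportion of those which have all their leaves dense, and are ergodic for the Lebesgue measure, tends to 1 as $d$ tends to infinity. This applies in particular to foliations of large degree on $\P^k$.
\end{abstract}

\noindent
{\bf Classification AMS 2020:} 37F75, 32S65, 32A60.

\section{Introduction} \label{introduction}

Let $X$ be a connected projective manifold of dimension $k\geq 2$ and let $L$ be an ample line bundle on $X$. A non-zero holomorphic section $F$ of $TX\otimes L^d$ is locally a vector field, defined up to a non-vanishing factor. Its integral curves form a singular foliation by Riemann surfaces $(X,\Lc,E)$, where $E$ is the zero set of $F$. The leaves are taken in $X\setminus E$. We call the foliation {\it minimal} if every leaf is dense in $X$, and {\it ergodic} if every measurable union of leaves has zero or full Lebesgue measure.

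These foliations are parametrized by the projective space $\Fc_d$ of lines in $H^0(X,TX\otimes L^d)$. Fix a Hermitian metric of positive curvature on $L$ and endow $X$ with the associated K\"ahler metric. The $L^2$ product of sections induces a Fubini--Study metric on $\Fc_d$. Denote by $\vol_d$ its volume, normalized to have mass 1. We will prove the following theorem.

\begin{theorem} \label{th_main}
There are open sets $\Uc_d\subset\Fc_d$ with $\vol_d(\Uc_d)\to 1$ as $d\to\infty$, such that every foliation in $\Uc_d$ has a finite singular set, is minimal, is ergodic, and admits no non-zero invariant transverse measure.
\end{theorem}

When $X=\P^k$ and $L={\cal O}(1)$, the space $\Fc_d$ parametrizes the foliations of degree $d+1$. With the standard metrics, $\vol_d$ is invariant under the unitary group. We get the following statement on algebraic differential equations.

\begin{corollary} \label{cor_main}
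Let $k\geq 2$. Among the foliations of degree $d$ on $\P^k$, the proportion of those which are minimal and ergodic tends to $1$ as $d$ tends to infinity.
\end{corollary}

The ergodic theory of singular foliations has been built on the Poincar\'e metric of the leaves. Its main objects are the harmonic currents \cite{FS1,FS2} and the hyperbolic entropy of Dinh, Nguy\^en and Sibony \cite{DNS1,DNS2}, see also Bacher \cite{Bacher}. The finiteness of entropy proved in \cite{DNS2} bounds the complexity created by leaves which go in and out of the singular flow boxes. It does not tell where the leaves go. Theorem \ref{th_main} answers this question for most foliations of large degree: every leaf enters every flow box. In particular, these foliations have no exceptional minimal set in the sense of Camacho, Lins Neto and Sad \cite{CLS}. Moreover, any non-zero directed harmonic current has full support, because its support in $X\setminus E$ is a union of leaves.

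The density of leaves is an old problem. For generic polynomial vector fields on $\C^2$, density and ergodicity are theorems of Khudai-Verenov and Il'yashenko, see \cite{IY}. Their proofs use the holonomy of the line at infinity, which is invariant. However, a generic foliation on $\P^k$ of degree at least 2 has no invariant algebraic curve, by Jouanolou \cite{Jouanolou} and Lins Neto--Soares \cite{LNS}. Coutinho and Pereira \cite{CP} extended this to large degrees on any projective manifold.

The closest earlier result is due to Loray and Rebelo \cite{LR}. In each degree at least 2, they obtained a non-empty open set of minimal, ergodic and rigid foliations on $\P^k$. They perturb special foliations, and the method gives no information on the size of this set. In the other direction, Alvarez and Deroin \cite{AD} found a non-empty open set of foliations of degree 2 on $\P^2$ with no dense leaf. So, minimality is not a generic property in every degree, and it is natural to ask how frequent it is. We do not know of an earlier result on this question. Nor do we know of an earlier construction of a minimal foliation on an arbitrary projective manifold.

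At the scale $d^{-1/2}$, a random section looks like a Gaussian entire vector field $\Phi$ on $\C^k$, see Bleher--Shiffman--Zelditch \cite{BSZ}. Hence, any local picture which is stable under perturbation is likely to occur somewhere in $X$. This principle comes from the work of Nazarov--Sodin \cite{NS} and Gayet--Welschinger \cite{GW} on random zero sets. In Section \ref{section_local}, we describe such a picture, called a blender. If all the leaves pass through it, the foliation is minimal and ergodic. The difficulty is that a blender is tiny and that we have to control every leaf.

In Section \ref{section_flat}, we show that a closed invariant set cannot lean on a large ball, except on an event of small probability. It will follow that every leaf comes within a large multiple of $d^{-1/2}$ of a given point. This is not enough to enter a blender, and the gap is closed in Section \ref{section_limit}. We add to $\Phi$ a large multiple of the radial vector field. This creates a singular point whose basin contains a large ball, while the relative change of the field is negligible just outside this ball. Thus, every leaf falls into the basin. A small change of the linear part then forces each leaf to accumulate on one of $k$ separatrices, and these can be aimed at a blender. Only finitely many coefficients of $\Phi$ are modified, so the whole picture has positive probability. We return to $X$ in Section \ref{section_proof}.

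The proof gives no rate for the convergence in Theorem \ref{th_main}. It also leaves open the uniqueness of the harmonic current for random foliations in dimension $k\geq 3$.

\bigskip
\noindent
{\bf Main notation.} We write $\langle z,w\rangle:=\sum z_j\overline w_j$ and $|z|$ for the Euclidean norm. The ball of center 0 and radius $r$ in $\C^k$ is $B_r$, and $\B$ is the unit ball of $\C^{k-1}$. A holomorphic vector field $F$ on an open set of $\C^k$ is seen both as a map into $\C^k$ and as a derivation. If $\ell$ is a linear form, $F^j\ell(y)$ is the $j$-th derivative at time 0 of $\ell$ along the integral curve issued from $y$. We put $m:=14k$. The letter $c$ denotes positive constants which may change from line to line.

\bigskip
\noindent
{\bf Invariant sets.} The leaves of a vector field on an open set $\Omega$ are its integral curves outside its zero set. An {\it invariant set} is, by convention, the closure in $\Omega$ of a non-empty union of leaves. It may contain zeros of the field, and it is preserved by the local flow.

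\bigskip
\noindent
{\bf Gaussian fields.} All Gaussian variables are centered and complex, with a law invariant under multiplication by $e^{i\theta}$. The law of a Gaussian vector field $F$ is determined by its covariance $\E[F(z)F(w)^*]$. The {\it limit field} is
$$\Phi(z):=\sum_{\alpha\in\mathbb{N}^k}\xi_\alpha{z^\alpha\over\sqrt{\alpha!}},$$
where the $\xi_\alpha$ are independent standard Gaussian vectors in $\C^k$. It is almost surely entire and its covariance is $e^{\langle z,w\rangle}\Id$.

\section{A stable local model} \label{section_local}

In this section, we describe a finite system of holonomy maps which makes the leaves dense. The covering argument goes back to the blenders of Bonatti and D\'iaz \cite{BD}. The idea of choosing the linear parts so as to keep the compositions quasi-conformal is due to Fakhari, Nassiri and Rajabzadeh \cite{FNR}. We include the proofs.

Put $\lambda:=1/100$. Let $\Kc$ be the compact set of square matrices $A$ of size $k-1$ with $\|A\|=1$ and $\|A^{-1}\|\leq 2$. Choose a finite $(1/100)$-dense subset of $\Kc$ and a finite $(\lambda/10)$-dense subset of $\overline\B$. Let $\sigma_1,\ldots,\sigma_{n_0}$ be all the affine maps $y\mapsto\lambda Ay+b$ with $A$ and $b$ in these two sets.

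The image of $\B$ by such a map $\sigma_i$ contains the ball of center $b$ and radius $\lambda/2$. So, there is $\epsilon_1>0$ such that any holomorphic map $f$ with $|f-\sigma_i|<\epsilon_1$ on $3\B$ has the following properties:
\begin{itemize}
\item[(B1)] $\|Df-\lambda A\|\leq\lambda/100$ and $\|D^2f\|\leq\lambda/1000$ on $2\B$;
\item[(B2)] $f(2\B)\subset{3\over2}\B$, and $f(\B)$ contains the closed ball of center $b$ and radius $\lambda/10$.
\end{itemize}

\begin{definition} \rm
A {\it blender} of a foliation is a holomorphic transversal, identified with $4\B$, together with holonomy maps $f_1,\ldots,f_{n_0}$ from a neighbourhood of $3\overline\B$ to $4\B$ such that $|f_i-\sigma_i|<\epsilon_1$ on $3\overline\B$. Each $f_i$ is given by a continuous family of paths in the leaves. A leaf is {\it caught} by the blender if it meets the part $\B$ of the transversal.
\end{definition}

The paths issued from $3\overline\B$ fill a compact set of regular points. Hence, after a small perturbation of the vector field, we still have a blender on the same transversal. For the same reason, the condition that the leaf through $x$ is caught is open with respect to $x$ and to the vector field.

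\begin{lemma} \label{lemma_model}
There are a polynomial vector field $Y$ on $\C^k$, a transversal, and constants $R_0,\epsilon_0>0$, such that any holomorphic vector field $G$ with $|G-Y|<\epsilon_0$ on $B_{R_0}$ has a blender in $B_{R_0}$ on this transversal.
\end{lemma}
\proof
Use coordinates $(x,y)\in\C\times\C^{k-1}$. Let $\Gamma\subset\C$ be a union of $n_0$ circles through 0 which meet each other only at 0. Parametrize them by $x_i(t)$, $0\leq t\leq 1$, starting from 0. The affine group of $\C^{k-1}$ is connected. So, it contains a smooth path $\gamma_i$ from the identity to $\sigma_i$ which is constant near its ends. The formula
$$Z(x_i(t))\,x_i'(t)=\gamma_i'(t)\circ\gamma_i(t)^{-1}$$
defines a continuous map $Z$ from $\Gamma$ to the space of affine vector fields on $\C^{k-1}$. Solving $dy/dx=Z(x)(y)$ along the $i$-th circle gives the map $\sigma_i$.

Since $\Gamma$ has zero area, the Hartogs--Rosenthal theorem allows us to approximate $Z$ uniformly on $\Gamma$ by a rational map $\widetilde Z$ with no pole on $\Gamma$. The monodromies of the new equation are as close as we wish to the $\sigma_i$. Let $g(x)$ be a common denominator of $\widetilde Z$ which does not vanish on $\Gamma$. The polynomial field $Y:=g(x)\big(1,\widetilde Z(x)(y)\big)$ has a blender on $\{0\}\times4\B$. We conclude by stability.
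\endproof

\begin{lemma} \label{lemma_zoom}
Consider a blender and a point $y\in\B$. There are injective maps $T_n:2\B\to{3\over2}\B$, $n\geq1$, which are compositions of the $f_i$, and positive numbers $\delta_n\to0$, such that $|T_n-y|\leq4\delta_n$ and the real Jacobian of $T_n$ is at least $c\,\delta_n^{2k-2}$ on $2\B$.
\end{lemma}
\proof
We construct by induction maps $T_n$ and points $y_n\in\B$ with $T_n(y_n)=y$. Writing $M_n:=DT_n(y_n)$ and $g_n:=M_n^{-1}(T_n-y)$, we require that
\begin{equation} \label{eq_zoom}
\|M_n\|\,\|M_n^{-1}\|\leq2\qquad\mbox{and}\qquad\|D^2g_n\|\leq1/100\ \mbox{ on }2\B.
\end{equation}
Since $Dg_n(y_n)=\Id$, the second inequality gives $\|Dg_n-\Id\|\leq3/100$ on $2\B$. We start with the identity map $T_0$ and $y_0:=y$.

Assume that step $n-1$ is done. The matrix $A':=M_{n-1}^{-1}/\|M_{n-1}^{-1}\|$ belongs to $\Kc$. Take $f$ among the $f_i$ whose model satisfies $\|A-A'\|\leq1/100$ and $|b-y_{n-1}|\leq\lambda/10$. By (B2), there is $y_n\in\B$ with $f(y_n)=y_{n-1}$. Define $T_n:=T_{n-1}\circ f$.

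By (B1), we have $Df(y_n)=\lambda(A'+A'')$ with $\|A''\|\leq1/50$. So, $M_n$ is a scalar multiple of $\Id+A'^{-1}A''$, and $\|A'^{-1}A''\|\leq1/25$. This gives the first inequality in \eqref{eq_zoom}. Next, we have $g_n=Df(y_n)^{-1}\,g_{n-1}\circ f$, with $\|Df(y_n)^{-1}\|\leq3/\lambda$ and $\|Df\|\leq2\lambda$. Hence,
$$\|D^2g_n\|\leq{3\over\lambda}\Big({4\lambda^2\over100}+{2\lambda\over1000}\Big)\leq{1\over100}\cdot$$
The induction is complete. The lemma holds with $\delta_n:=\|M_n\|\leq(2\lambda)^n$, since $T_n=y+M_ng_n$, $g_n(y_n)=0$ and $\|Dg_n-\Id\|\leq3/100$.
\endproof

\begin{proposition} \label{prop_blender}
Assume that $(X,\Lc,E)$ has a blender which catches all its leaves. Then, the foliation is minimal, ergodic, and has no non-zero invariant transverse measure.
\end{proposition}
\proof
A given leaf contains a point $z$ of $\B$. For any $y\in\B$, it contains the points $T_n(z)$ of Lemma \ref{lemma_zoom}, which tend to $y$. So, its closure contains $\B$ and therefore all the leaves.

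Let $S$ be a measurable union of leaves of positive measure and let $S'$ be its trace on $2\B$. Countably many holonomy maps connect the flow boxes of $X\setminus E$ to $\B$. So, $S'\cap\B$ has positive measure. Apply Lemma \ref{lemma_zoom} to a Lebesgue density point $y$ of this set. The image of $2\B\setminus S'$ by $T_n$ avoids $S'$ and lies in the ball of center $y$ and radius $4\delta_n$. Thus, its volume is $o(\delta_n^{2k-2})$. The bound on the Jacobian implies that $2\B\setminus S'$ is negligible. Hence, so is the complement of $S$.

Finally, two different points $y$ give two holonomy maps which send ${3\over2}\B$ onto disjoint subsets of ${3\over2}\B$. An invariant transverse measure has finite mass on ${3\over2}\B$, so it vanishes there. Since every leaf meets $\B$, it vanishes everywhere.
\endproof

\section{Leaves near a real hyperplane} \label{section_flat}

In this section, we show that an invariant set which stays almost on one side of a real hyperplane through one of its points imposes many conditions on the vector field. We then bound the probability of these conditions. We begin with a maximum principle which allows zeros of the field.

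\begin{lemma} \label{lemma_max}
Let $K$ be an invariant set of a holomorphic vector field $G$ on an open set $\Omega\subset\C^k$. Let $U\Subset\Omega$ be an open set which meets $K$. Then, $K$ meets $\partial U$, and any pluriharmonic function $u$ on $\Omega$ satisfies $u\leq\max_{K\cap\partial U}u$ on $K\cap U$.
\end{lemma}
\proof
For $\epsilon>0$, the function $u+\epsilon(|z|^2+\log|G|)$ is upper semi-continuous, equal to $-\infty$ exactly at the zeros of $G$, and strictly subharmonic on the leaves. Its maximum on $K\cap\overline U$ is attained at a regular point. The leaf of this point is contained in $K$, so the point lies on $\partial U$. Letting $\epsilon\to0$ gives the inequality at the regular points of $K\cap U$, which are dense in this set.
\endproof

\begin{definition} \rm
Let $F$ be a holomorphic vector field near $\overline B_5$. We say that $F$ is {\it $\eta$-flat} if there are $x\in\overline B_1$ and a linear form $\ell$ of norm 1 with the following property: for every $0<\rho\leq1$, there is a point $y$ such that
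\begin{equation} \label{eq_flat}
|y-x|=\rho\qquad\mbox{and}\qquad|F^j\ell(y)|\leq\eta\quad\mbox{for }1\leq j\leq m.
\end{equation}
For $s\geq2$, we say that $F$ is {\it $s$-regular} if $|F|<\log s$ on $\overline B_5$ and $F$ is not $s^{-1/3}$-flat.
\end{definition}

By compactness, being $\eta$-flat is a closed condition on $F$. So, being $s$-regular is an open condition. In the next statement, we allow the invariant set to belong to a second field $G$. This will be essential in Section \ref{section_limit}.

\begin{proposition} \label{prop_flat}
There is $s_0$, depending only on $k$, with the following property. Let $s\geq s_0$ and $\eta:=s^{-1/2}$. Let $F,G$ be holomorphic vector fields near $\overline B_5$ and $K$ an invariant set of $G$ in $B_5$. Let $x\in K\cap\overline B_1$, let $\ell$ be a linear form of norm $1$, and put $h(z):=\Re\ell(z-x)$. Assume that
\begin{itemize}
\item[\rm(H1)] $h\leq2\eta$ on $K$;
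\item[\rm(H2)] $|G|\leq(\log s)^3$ on $K$;
\item[\rm(H3)] $|G-F|\leq\eta$ on $K\cap\{h\leq\eta/2\}$.
\end{itemize}
Then, $F$ is not $s$-regular.
\end{proposition}
\proof
We can assume that $|F|<\log s$ on $\overline B_5$, and we show that $F$ is $s^{-1/3}$-flat. Put $\Lambda:=(\log s)^3$ and fix $0<\rho\leq1$. Apply Lemma \ref{lemma_max} to
$$U:=\big\{|z-x|<\rho,\ |h|<\eta/4\big\}\qquad\mbox{and}\qquad u(z):=\Re\cos\big(2\pi\eta^{-1}\ell(z-x)\big).$$
We have $u(x)=1$, and $u=0$ where $|h|=\eta/4$. So, there is $y\in K$ with $|y-x|=\rho$ and $|h(y)|\leq\eta/4$.

Let $\varphi(\zeta)$ and $\psi(\zeta)$ be the integral curves of $G$ and $F$ issued from $y$. The first one stays in $K$, where (H2) holds. Hence, both are defined for $|\zeta|<1/\Lambda$ and take their values in $B_3$.

By (H1), the harmonic function $2\eta-h\circ\varphi$ is non-negative on this disc. Its value at 0 is between $7\eta/4$ and $9\eta/4$. The inequalities of Harnack and Borel--Carath\'eodory give
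$$h(\varphi(\zeta))\leq\eta/2\qquad\mbox{and}\qquad|\ell(\varphi(\zeta)-y)|\leq\eta\qquad\mbox{for }|\zeta|\leq{1\over13\Lambda}\cdot$$
So, (H3) applies and $|\varphi'-F\circ\varphi|\leq\eta$ on this smaller disc. By Cauchy's estimate, $F$ is $\Lambda$-Lipschitz on $B_3$. Gronwall's lemma along the radii yields $|\psi-\varphi|\leq\eta$ there. Therefore, $|\ell(\psi-y)|\leq2\eta$ on the smaller disc, and we obtain
$$|F^j\ell(y)|\leq2\,j!\,(13\Lambda)^j\eta\leq s^{-1/3}\qquad\mbox{for }1\leq j\leq m,$$
provided that $s_0$ is large enough.
\endproof

\begin{proposition} \label{prop_proba}
There are $\epsilon_2>0$ and $c>0$, depending only on $k$, with the following property. Let $F$ be a Gaussian holomorphic vector field on $B_7$ whose covariance is within $\epsilon_2$ of $e^{\langle z,w\rangle}\Id$ on $B_7\times B_7$. Then, for every $s\geq2$,
$$\Prob\big(F\mbox{ is not $s$-regular}\big)\leq c\,s^{-3k}.$$
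\end{proposition}
\proof
Put $N:=2k+20km$. We first observe that the following Gaussian vectors have covariance matrices bounded from below by a positive constant:
\begin{itemize}
\item[(G1)] the jet of order $m$ of $F$ at a point of $\overline B_2$;
\item[(G2)] the values of $F$ at $N$ points of $\overline B_2$ with mutual distances at least $1/N$.
\end{itemize}
For $F=\Phi$, this follows from polynomial interpolation and compactness. The general case follows from Cauchy's estimates if $\epsilon_2$ is small.

We can assume that $s$ is large. Put
$$\Lambda:=\log s,\qquad\eta:=s^{-1/3},\qquad\delta:=\eta^{1/(2m)}.$$
The maximum of $|F|^2$ on $\overline B_5$ is at most a constant times the mean of $|F|^2$ on $B_6$. By Jensen's inequality, a small multiple of this mean has a bounded exponential moment. Hence, $|F|<\Lambda$ on $\overline B_5$ outside an event of probability $O(e^{-c\Lambda^2})$, which is $O(s^{-3k})$.

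It remains to show that the probability that $|F|<\Lambda$ on $\overline B_5$ and $F$ is $\eta$-flat is $O(\eta^{9k})$. For such a field, the derivatives of order at most $m$ are $O(\Lambda)$ on $\overline B_3$. Let $x,\ell$ be as in the definition of flatness and let $y_1,\ldots,y_N$ satisfy \eqref{eq_flat} with $\rho=1/N,2/N,\ldots,1$. We distinguish two cases.

\medskip\noindent
{\bf Case 1.} Assume that $|F(y_i)|\geq\delta$ for some $i$. Fix $\eta$-dense subsets of $\overline B_2$ and of the unit sphere of linear forms, with $O(\eta^{-2k})$ elements each. Some pair $(y,\ell')$ of their elements satisfies
\begin{equation} \label{eq_case1}
|F(y)|\geq\delta/2\qquad\mbox{and}\qquad|F^j\ell'(y)|\leq c\Lambda^m\eta\quad\mbox{for }2\leq j\leq m.
\end{equation}
Consider a fixed pair $(y,\ell')$ and put $v:=F(y)$. We have
$$F^j\ell'(y)=\ell'\big(D^{j-1}F(y)[v,\ldots,v]\big)+Q_j,$$
where $Q_j$ only depends on the jet of order $j-2$ of $F$ at $y$. Condition on this jet. By (G1), the law of $F^j\ell'(y)$ is then a translate of a Gaussian law on $\C$ with variance at least $c|v|^{2j-2}$. When $|v|\geq\delta/2$, this variance is at least $c\eta$. So, the conditional probability of the $j$-th inequality in \eqref{eq_case1} is $O(\Lambda^{2m}\eta)$. Taking $j=2,\ldots,m$ successively and summing over the pairs, we bound the probability of Case 1 by
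$$c\,\eta^{-4k}\big(\Lambda^{2m}\eta\big)^{m-1}\leq c\,\Lambda^{2m^2}\eta^{10k-1}=O(\eta^{9k}).$$

\medskip\noindent
{\bf Case 2.} Assume that $|F(y_i)|<\delta$ for every $i$. Approximate $x$ by a point $x'$ of a fixed $\delta$-dense subset of $\overline B_1$, with $O(\delta^{-2k})$ elements. Then, approximate $y_i$ by a point $y_i'$ of a fixed $\delta$-dense subset of the sphere of center $x'$ and radius $i/N$. This last set has $O(\delta^{-2k+1})$ elements. We get $|F(y_i')|\leq c\Lambda\delta$ for every $i$. By (G2), for fixed points $y_i'$, this event has probability $O((\Lambda\delta)^{2kN})$. So, the probability of Case 2 is at most
$$c\,\delta^{-2k}\,\delta^{-(2k-1)N}(\Lambda\delta)^{2kN}=c\,\Lambda^{2kN}\delta^{N-2k}=c\,\Lambda^{2kN}\eta^{10k}=O(\eta^{9k}).$$
This proves the proposition.
\endproof

\section{The limit vector field} \label{section_limit}

For $r<R$, denote by $\Oc(r,R)$ the set of holomorphic vector fields on $B_R$ which do not vanish on $\partial B_r$ and have a blender catching the leaves of all the points of $\partial B_r$. Here, the leaves are taken in $B_R$. Since $\partial B_r$ is compact, this set is open for the locally uniform convergence. The purpose of this section is the following result, where the point is that $p$ does not depend on $r$.

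\begin{proposition} \label{prop_limit}
There is $p>0$ such that, for every integer $r\geq1$, there is $R>r$ with $\Prob\big(\Phi|_{B_R}\in\Oc(r,R)\big)\geq p$.
\end{proposition}

For an entire vector field $F$ and a point $q\in\C^k$, define
$$F_q(z):=e^{-\langle z,q\rangle-|q|^2/2}F(q+z).$$
The leaves of $F_q$ are translates of those of $F$, and we have
\begin{equation} \label{eq_weight}
|F_q(z)|=e^{|z|^2/2}\,|F(q+z)|\,e^{-|q+z|^2/2}.
\end{equation}
A direct computation of the covariance shows that $\Phi_q$ has the same law as $\Phi$. Fix a lattice $\Zc\subset\C^k$ such that every point is at distance less than 1 from $\Zc$. Let $Y,R_0,\epsilon_0$ be as in Lemma \ref{lemma_model}. We will deduce Proposition \ref{prop_limit} from a deterministic statement.

\begin{proposition} \label{prop_affine}
Let $F$ be an entire vector field such that
\begin{itemize}
\item[\rm(T1)] $F_q$ is $|q|$-regular for all but finitely many $q\in\Zc$;
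\item[\rm(T2)] $|F_q-Y|<\epsilon_0/2$ on $B_{R_0}$ for infinitely many $q\in\Zc$.
\end{itemize}
Then, there is a non-empty open set of affine vector fields $P$ such that $F+P$ has a blender which catches all its leaves.
\end{proposition}

We first derive Proposition \ref{prop_limit} from this statement.

\medskip\noindent
{\bf Proof of Proposition \ref{prop_limit}.}
By Proposition \ref{prop_proba} and the Borel--Cantelli lemma, $\Phi$ satisfies (T1) almost surely. The event that $|\Phi-Y|<\epsilon_0/2$ on $B_{R_0}$ has a positive probability $p_0$. Indeed, $Y$ is a polynomial, the coefficients of $\Phi$ are independent with positive densities, and the tails of the series tend to 0 on $B_{R_0}$. The same event for $\Phi_q$ also has probability $p_0$. By Fatou's lemma, (T2) holds with probability at least $p_0$.

Let $\Oc(r)$ be the open set of entire fields whose restriction to some $B_R$ belongs to $\Oc(r,R)$. Let $\Nc(r)$ be the closed set of entire fields which vanish somewhere on $\partial B_r$. Consider the Borel set
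$$\Sc:=\bigcap_{r=1}^\infty\big(\Oc(r)\cup\Nc(r)\big).$$
By compactness of the spheres, $\Sc$ contains every field having a blender which catches all its leaves.

Write $\Phi=\Phi'+\Phi''$, where $\Phi'$ is the affine part of the Taylor series at 0. The two terms are independent and $\Phi'$ has a positive density. By Proposition \ref{prop_affine}, with probability at least $p_0$, the set of affine fields $P$ such that $P+\Phi''\in\Sc$ has non-empty interior. Fubini's theorem shows that $2p:=\Prob(\Phi\in\Sc)$ is positive.

Finally, $\Nc(r)$ has probability 0. To see this, fix $\Lambda$ and a $\delta$-dense subset of $\partial B_r$ with $O(\delta^{-2k+1})$ points. If $\Phi\in\Nc(r)$ and $|\Phi|\leq\Lambda$ on $B_{r+1}$, then $|\Phi|\leq c\Lambda\delta$ at one of these points. This has probability $O(\delta)$, and we let $\delta\to0$ and then $\Lambda\to\infty$. So, $\Oc(r)$ has probability at least $2p$. The conditions $\Phi|_{B_R}\in\Oc(r,R)$ increase with $R$, and the result follows.
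\hfill$\square$

\bigskip

We now prove Proposition \ref{prop_affine}. Let $r_0$ be a large number, depending on $F$, and define
$$t:=r_0^{-1}(\log r_0)^2e^{r_0^2/2}.$$
We only consider affine fields of the form
$$P(z)=tz-F(0)-DF(0)z+Q(z),$$
where $Q$ is affine and $|Q(z)|\leq1+|z|$. Put $G:=F+P$. By (T1) and \eqref{eq_weight}, there is a constant $c_F$, independent of $r_0$ and $Q$, such that
\begin{equation} \label{eq_radial}
|G(z)-tz|\leq c_F\log(2+|z|)\,e^{|z|^2/2}\qquad\mbox{on }\C^k.
\end{equation}
The function $\rho\mapsto\rho e^{-\rho^2/2}$ is decreasing for $\rho\geq1$. So, $t|z|e^{-|z|^2/2}$ is at least $(\log r_0)^2$ when $1\leq|z|\leq r_0$, and at most $(\log r_0)^2$ when $|z|\geq r_0$. For $r_0$ large, we deduce that
\begin{equation} \label{eq_inward}
\Re\langle G(z),z\rangle>0\qquad\mbox{for }1\leq|z|\leq r_0.
\end{equation}
The next lemma is the key step.

\begin{lemma} \label{lemma_ball}
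If $r_0$ is large enough, then for every $Q$ as above, every leaf of $G$ meets $\overline B_{r_0}$.
\end{lemma}
\proof
Assume that a leaf avoids $\overline B_{r_0}$ and let $K$ be its closure. This set is connected, and it is unbounded by Lemma \ref{lemma_max}. Put
$$r_1:=\min_{z\in K}|z|\geq r_0\qquad\mbox{and}\qquad r:=\max\big(r_1,\,r_0+r_0^{-1/2}\big).$$
There is a point $x\in K$ with $|x|=r$. We do not take a point of $K$ nearest to 0, because $P$ might not be negligible there. Choose $q\in\Zc$ with $|q-x|<1$, and put
$$s:=|q|,\qquad\eta:=s^{-1/2},\qquad h(z):=-r^{-1}\Re\langle z-x,x\rangle.$$
We check the hypotheses of Proposition \ref{prop_flat} for $F_q$, $G_q$ and the translate of $K$ by $-q$. Let $z$ be a point of $K$ with $|z-q|<5$.

We have $r_1^2\leq|z|^2\leq r^2-2rh(z)+36$. Hence, $h(z)\leq r-r_1+18/r$. If $r>r_1$, then $r-r_1\leq r_0^{-1/2}$ and $s\leq r_0+2$. In all cases, we get $h(z)\leq2\eta$. This is (H1).

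Since $|z|\geq r_0$ and $r_0$ is large, we have $|P(z)|\leq2t|z|$. Thus,
\begin{equation} \label{eq_P}
|P(z)|e^{-|z|^2/2}\leq2\,{|z|\over r_0}\,(\log r_0)^2e^{-(|z|^2-r_0^2)/2}\leq2(\log r_0)^2.
\end{equation}
Together with (T1) and \eqref{eq_weight}, this gives
$$|G_q(z-q)|\leq\log s+2e^{25/2}(\log r_0)^2\leq(\log s)^3.$$
This is (H2).

Assume now that $h(z)\leq\eta/2$. Then, $|z|\geq r-h(z)\geq r-\eta/2$. We have $r\geq r_0+r_0^{-1/2}$ and $\eta\leq(r_0-1)^{-1/2}$. So, $|z|-r_0\geq{2\over5}r^{-1/2}$ and therefore $|z|^2-r_0^2\geq\sqrt r/3$. The first inequality in \eqref{eq_P} yields
$$|G_q(z-q)-F_q(z-q)|=|P_q(z-q)|\leq c\,r\,e^{-\sqrt r/6}\leq\eta.$$
This is (H3).

We conclude that $F_q$ is not $|q|$-regular. Since $|q|\geq r_0-1$, this contradicts (T1) when $r_0$ is large.
\endproof

\noindent
{\bf End of the proof of Proposition \ref{prop_affine}.}
By \eqref{eq_radial}, the field $G/t$ is uniformly close to the radial field on $B_2$ when $r_0$ is large. We fix $r_0$ such that \eqref{eq_inward} and Lemma \ref{lemma_ball} hold, and such that $\|DG/t-\Id\|\leq1/10$ on $\overline B_1$. Then, $G$ has a unique zero $a$ in $B_1$. Put $M:=DG(a)/t$. Both $a$ and $M$ depend continuously on $Q$. For $Q=0$, we have $a=0$ and $M=\Id$.

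Let $\phi^\tau$ be the flow of $G/t$ in real time. By \eqref{eq_inward}, the backward orbit of any point of $\overline B_{r_0}$ enters $\overline B_1$ and stays there. For $z\in\overline B_1$, we have $|\phi^{-\tau}(z)-a|\leq2e^{-9\tau/10}$. So, by Lemma \ref{lemma_ball}, every leaf of $G$ contains points arbitrarily close to $a$.

We use Poincar\'e's linearization, which is given here by
$$\Psi(z):=\lim_{\tau\to+\infty}e^{\tau M}\big(\phi^{-\tau}(z)-a\big)\qquad\mbox{for }z\in B_1.$$
The derivative in $\tau$ of this expression is $O(e^{11\tau/10}e^{-18\tau/10})$. So, the limit is uniform in $z$ and $Q$. The map $\Psi$ sends $a$ to 0, has differential $\Id$ at $a$, and transforms $G/t$ into the linear field $v\mapsto Mv$. For $Q$ small, its local inverse $\Psi^{-1}$ is defined on a fixed ball $B_\kappa$ and depends continuously on $Q$.

By \eqref{eq_weight}, $P_q$ tends to 0 on $B_{R_0}$ as $q\to\infty$, uniformly in $Q$. By (T2) and Lemma \ref{lemma_model}, we can fix $q$ such that all the fields $G$ have a blender near $q$, on the same transversal.

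Take first $Q=0$ and a leaf caught by this blender. It contains a point $\Psi^{-1}(u)$ with $u\in B_\kappa\setminus\{0\}$. By stability, there is a ball $U\subset B_\kappa\setminus\{0\}$ containing $u$ such that, for all small $Q$, the leaves of the points of $\Psi^{-1}(U)$ are caught.

Among these small $Q$, consider those for which $M$ has $k$ eigenvalues $\mu_1,\ldots,\mu_k$ with distinct arguments, and associated eigenvectors $u_1,\ldots,u_k$ in $U$. This is an open condition. It is satisfied by $Q(z)=t(M'-\Id)z$, where $M'$ is a suitable matrix close to $\Id$ which is diagonal in a basis contained in $U$. Indeed, for this choice, $a=0$ and $M=M'$. We claim that, for every $Q$ in this non-empty open set, all the leaves of $G$ are caught.

A given leaf contains points $\Psi^{-1}(v)$ with $v=\sum v_lu_l$ non-zero and as small as we wish. The $\mu_l$ are close to 1. Among the indices with $v_l\not=0$, let $j$ be the one for which the argument of $\mu_l$ is the smallest. For $\tau\geq0$ and $\zeta=i\tau/\mu_j$, we have
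$$|e^{\mu_l\zeta}|=e^{-\tau\Im(\mu_l/\mu_j)}.$$
This is equal to 1 for $l=j$, and it decreases to 0 for the other indices with $v_l\not=0$. So, for $v$ small, the curve $e^{\zeta M}v$ stays in $B_\kappa$ and accumulates at $v_ju_j$.

The punctured disc $(\C u_j\cap B_\kappa)\setminus\{0\}$ is an integral curve of the linear field, and it contains $u_j\in U$. Hence, the leaf of $\Psi^{-1}(v_ju_j)$ is caught. This is an open condition on the point, so the given leaf is caught as well.
\hfill$\square$

\section{Minimality and ergodicity: end of the proof} \label{section_proof}

In this section, $F$ is the standard Gaussian element of $H^0(X,TX\otimes L^d)$ for the $L^2$ product. The law of its class in $\Fc_d$ is $\vol_d$. We always assume that $d$ is large.

We normalize the K\"ahler metric as follows, which does not change $\vol_d$. Near each point $x$, there are holomorphic coordinates $w$ centered at $x$ and isometric at $x$, and a holomorphic frame ${\bf e}$ of $L$, such that $-\log|{\bf e}|^2=|w|^2+O(|w|^3)$. By compactness, they can be chosen on balls of a fixed radius, with bounds independent of $x$. Write $F=\sum f_j(w)\,\partial/\partial w_j\otimes{\bf e}^d$ and define the rescaled field
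$$F_x(z):=(\pi/d)^{k/2}\big(f_1,\ldots,f_k\big)(z/\sqrt d).$$
It is defined for $|z|<c\sqrt d$, and it describes the foliation in the coordinates $z=\sqrt d\,w$.

The covariance of $F$ is the Bergman kernel ${\bf B}_d(x,y)$ of $TX\otimes L^d$. We use two classical facts, see \cite[Section 4.1]{MM}. First, $(\pi/d)^k{\bf B}_d(x,x)$ tends to $\Id$ uniformly on $X$. Second, $d^{-k}{\bf B}_d(x,y)$ tends to 0 uniformly on compact sets outside the diagonal. The following consequence is a form of the scaling limit of \cite{BSZ}.

\begin{lemma} \label{lemma_scaling}
As $d\to\infty$, the covariance of $F_x$ converges to $e^{\langle z,z'\rangle}\Id$ locally uniformly in $(z,z')$, and uniformly in $x$. If $x_1,\ldots,x_n$ are distinct points and $R>0$, then $(F_{x_1},\ldots,F_{x_n})$ converges in law on $B_R$ to $n$ independent copies of $\Phi$.
\end{lemma}
\proof
At the point of rescaled coordinates $z$, we have $|{\bf e}^d|^2=e^{-|z|^2+o(1)}$. So, the first fact gives the convergence for $z=z'$. The covariances are holomorphic in $(z,\overline z')$, and they are locally bounded by the Cauchy--Schwarz inequality. Any limit, along any sequence of centers $x$, is determined by its values for $z=z'$. This proves the first assertion.

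By the second fact, the covariance of $F_{x_i}$ with $F_{x_j}$ tends to 0 for $i\not=j$. The local bounds on $\E|F_{x_i}|^2$ and Montel's theorem show that the laws are tight. Their limits are Gaussian with the required covariance.
\endproof

\begin{lemma} \label{lemma_approach}
There is $c_1>0$ such that the following holds for all large $r$ and $d$. For each $o\in X$, there is an open set of sections, of probability at least $1-c_1r^{-k}$, for which the closure of every leaf is at distance at most $r/\sqrt d$ from $o$.
\end{lemma}
\proof
Let $\Zc_d$ be a maximal subset of $X$ whose points have mutual distances at least $1/(2\sqrt d)$. For $q\in\Zc_d$, put $s(q):=\sqrt d\dist(q,o)$. For $s\geq1$, there are $O(s^{2k})$ points with $s(q)\leq s$. Consider the sections $F$ such that $F_q$ is $s(q)$-regular for every $q\in\Zc_d$ with $s(q)\geq r-1$. They form an open set. By Lemma \ref{lemma_scaling} and Proposition \ref{prop_proba}, its complement has probability at most
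$$c\sum_{s(q)\geq r-1}s(q)^{-3k}\leq c_1r^{-k}.$$

Let $F$ be in this open set and let $K$ be the closure of a leaf. Let $x$ be a point of $K$ nearest to $o$, and assume that $\dist(x,o)>r/\sqrt d$. Choose $q\in\Zc_d$ with $\dist(q,x)\leq1/(2\sqrt d)$. Then, $s:=s(q)\geq r-1$.

Let $\iota$ be a third of the injectivity radius of $X$ and put $\rho:=\min(\dist(x,o),\iota)$. Since $X$ has finite diameter, $\rho\sqrt d\geq cs$. Let $o'$ be the point at distance $\rho$ from $x$ on a minimizing geodesic from $x$ to $o$. By the triangle inequality, the minimum on $K$ of $u:=\sqrt d\dist(\cdot,o')$ is attained at $x$.

We work in the rescaled coordinates $z$ at $q$, where $x\in\overline B_1$. The function $u$ is smooth on $B_5$. Its gradient has norm between $1/2$ and $2$, and its second derivatives are $O(1/(\rho\sqrt d))=O(1/s)$. Write $-du(x)$ as a positive multiple of $\Re\ell$, where $\ell$ is a complex linear form of norm 1. By Taylor's formula,
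$$\Re\ell(z-x)\leq c/s\leq2s^{-1/2}\qquad\mbox{for }z\in K\cap B_5.$$
So, Proposition \ref{prop_flat} applies with both fields equal to $F_q$. It shows that $F_q$ is not $s$-regular, which is a contradiction.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{th_main}.}
Let $\Uc_d$ be the interior of the set of foliations in $\Fc_d$ which have all the properties stated in the theorem. For $d$ large, $TX\otimes L^d$ is generated by its sections. So, by Sard's theorem, the sections with only non-degenerate zeros form an open set of probability 1. For them, $E$ is finite.

Fix $n$ distinct points $o_1,\ldots,o_n$ and a large integer $r$. Let $p$ and $R$ be given by Proposition \ref{prop_limit} for the radius $2r$. Consider the sections $F$ such that
\begin{itemize}
\item[(i)] the zeros of $F$ are non-degenerate;
\item[(ii)] $F$ belongs to the open set of Lemma \ref{lemma_approach} for each of $o_1,\ldots,o_n$;
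\item[(iii)] the restriction of $F_{o_i}$ to $B_R$ belongs to $\Oc(2r,R)$ for at least one $i$.
\end{itemize}
They form an open set.

Take such a section and an index $i$ as in (iii). Let $K$ be the closure of any leaf. By (ii), $K$ meets the ball $B_{2r}$ of the rescaled chart at $o_i$. By Lemma \ref{lemma_max}, it meets $\partial B_{2r}$. By (iii), it contains a regular point whose leaf is caught by the blender of $F_{o_i}$. This condition on the point is open, so the original leaf is caught too. Thus, one blender catches all the leaves. By Proposition \ref{prop_blender}, the class of $F$ belongs to $\Uc_d$.

Since $\Oc(2r,R)$ is open, Lemma \ref{lemma_scaling} shows that the lower limit of the probability of (iii) is at least $1-(1-p)^n$. Therefore,
$$\liminf_{d\to\infty}\vol_d(\Uc_d)\geq1-(1-p)^n-nc_1r^{-k}.$$
The constants $p$ and $c_1$ do not depend on $r$ or $n$. We let first $r$ and then $n$ tend to infinity, and obtain $\vol_d(\Uc_d)\to1$.
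\hfill$\square$

\end{document}
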